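\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\gamma}
\newcommand{\e}{\eta}
\newcommand{\al}{\alpha}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{Existence and uniqueness for patch solutions with very singular velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The patch problem for the generalized SQG equation with kernel $|x|^{-\al}$ is known to be locally solvable for $\al<2$. We prove that it is well posed for all $\al<3$, and in fact for every radial kernel of symbol type with a locally finite first moment. This condition is sharp. The new range includes Ohkitani's logarithmic model, for which we also obtain global weak solutions that are patches at every time.
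\end{abstract}

\section{Introduction}

Several basic models of two dimensional fluid dynamics describe a scalar carried by an incompressible velocity which the scalar itself generates. The vorticity form of the Euler equation and the surface quasi-geostrophic equation (SQG) \cite{CMT} are the best known. They belong to the family
\begin{equation}\label{pde}
\theta_t+u\cdot\nabla\theta=0,\qquad u=\nabla^\perp(G*\theta),
\end{equation}
where $\nabla^\perp=(-\p_2,\p_1)$ and $G=G(|x|)$ is smooth away from the origin. The kernels $G(r)=r^{-\al}$ give the generalized SQG equations, with SQG at $\al=1$.

For $\al\geq2$ the convolution diverges, but only by a multiple of $\theta$, which plays no role because $\nabla^\perp\theta\cdot\nabla\theta=0$. With $\Lambda=(-\Delta)^{1/2}$ and up to constant factors, one gets $u=\nabla^\perp\Lambda^{\al-2}\theta$ for $2<\al<4$. For $\al=2$ one gets the model of Ohkitani \cite{O}, $u=\nabla^\perp(\log\Lambda)\theta$. Its usual version, with multiplier $\log(10+\Lambda)$, corresponds to
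\begin{equation}\label{ohk}
G(r)=\frac1{2\pi}\int_0^\infty\frac{e^{-10\sigma}\,d\sigma}{(\sigma^2+r^2)^{3/2}}.
\end{equation}

We study patches, that is, solutions $\theta=\chi_{D(t)}$. For a vector field $b$ put
$$
G_b(x,y)=\nabla G(x-y)\cdot(b(x)-b(y)).
$$
Symmetrizing the nonlinear term of \eqref{pde} leads to the form
\begin{equation}\label{B}
B(D;\vp)=-\frac12\lim_{\delta\to0}\iint_{D\times D,\ |x-y|>\delta}G_{\nabla^\perp\vp}(x,y)\,dxdy .
\end{equation}
We call $D(t)$ a \emph{patch solution} if
\begin{equation}\label{weak}
\mathcal{R}(D;\vp,t):=\int_{D(t)}\vp\,dx-\int_{D(0)}\vp\,dx-\int_0^t\Big(\int_{D(t')}\vp_t\,dx+B(D(t');\vp)\Big)dt'=0
\end{equation}
for all $t$ and all test functions, by which we mean smooth functions $\vp(x,t)$ that are bounded together with their derivatives. Let $\T=\R/\mathbb{Z}$. A patch solution is \emph{regular} on $[0,T]$ if $D(t)$ is the interior of a curve $x\in L^\infty(0,T;H^4(\T))\cap \mathrm{Lip}([0,T];H^1(\T))$ satisfying the arc-chord condition $|x(\g+\e,t)-x(\g,t)|\geq c|\e|$ for $|\e|\le1/2$.

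For the Euler equation, smooth patches stay smooth for all time, by the theorem of Chemin \cite{Ch}; see also Bertozzi and Constantin \cite{BC}. For SQG, Rodrigo \cite{R} solved the problem locally for $C^\infty$ fronts. Gancedo \cite{G} proved existence in Sobolev spaces for $0<\al\leq1$, and C\'ordoba, C\'ordoba and Gancedo \cite{CCG} proved uniqueness for $\al=1$. Chae, Constantin, C\'ordoba, Gancedo and Wu \cite{CCCGW} extended existence to $1<\al<2$, for $H^4$ curves. Later work has lowered the regularity \cite{GP,GNP}, recently down to $H^2$ for SQG \cite{CS}, has enlarged the lifespan near the disc \cite{BCGS}, and has treated several kernels at once \cite{Ma}. To our knowledge, no existence or uniqueness theorem for patches covers $\al\geq2$.

The equation does change character at that exponent. Chae, Jeong and Oh \cite{CJO} showed that degenerate dispersion makes \eqref{pde} ill posed in Sobolev spaces of high order when the multiplier is unbounded. For Ohkitani's model, smooth solutions have been constructed with a Sobolev exponent that decreases in time \cite{CJNO}. We will see that sharp fronts suffer no such loss, and that for them the threshold is $\al=3$. Our assumption on the kernel is
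\begin{equation}\label{G}
N_j(G;M):=\sum_{i\leq j}\int_0^Mr^{2+i}|G^{(i)}(r)|\,dr<\infty\qquad\mbox{for all }j\geq0,\ M>0 .
\end{equation}
No sign or homogeneity is required.

Identify $\R^2$ with $\mathbb{C}$ and orient $\p D$ counterclockwise, with arc length $s$, tangent $\tau=e^{i\vt}$, outer normal $n=-i\tau$ and curvature $\kappa$. For a Lipschitz kernel, Green's formula gives $u(x)=-\oint G(|x-y|)\tau(y)ds(y)$. The normal velocity is therefore
$$
V(x)=\oint G(|x-y|)\sin(\vt(y)-\vt(x))\,ds(y).
$$
Following Hou, Lowengrub and Shelley \cite{HLS}, we use a parameterization of constant speed, $\p_\g x=Le^{i\vt}$. The unknowns are the length $L$ and the angle $\vt$, with $\vt-2\pi\g$ periodic. Primes denote derivatives in $\g$, and
$$
\delta_+f=f(\g+\e)-f(\g),\qquad \delta_-f=f(\g)-f(\g-\e),\qquad \bar f=\int_0^1f(\g+\sigma\e)\,d\sigma .
$$
The bar always denotes this average. Pairing the points $\g+\e$ and $\g-\e$, we get
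\begin{equation}\label{V}
V=\int_0^{1/2}\delta_-\Phi\,d\e,\qquad \Phi=L\,G\big(L\e\,|\overline{e^{i\vt}}|\big)\sin(\delta_+\vt).
\end{equation}
This expression remains meaningful under \eqref{G}.

If $x_t=Vn+W\tau$, differentiation in $\g$ gives $L_t=W'+\vt'V$ and $L\vt_t=-V'+W\vt'$. Let $\p^{-1}f$ be the primitive of $f-\int f$ with mean zero. Taking $W$ with mean zero, we arrive at the system
\begin{equation}\label{sys}
\vt_t=F:=\frac1L\big(-V'+W\vt'\big),\qquad L_t=\ell:=\int_\T\vt'V\,d\g,\qquad W=-\p^{-1}(\vt'V).
\end{equation}
For $M\geq2$ we say that $(\vt,L)$ is \emph{$M$-admissible} if
$$
\|\vt'''\|_{L^2}\leq M,\qquad M^{-1}\leq L\leq M,\qquad |\overline{e^{i\vt}}|\geq M^{-1}\quad\mbox{for all }\g\in\T,\ 0<\e\leq\tfrac12 .
$$
The last inequality is the arc-chord condition. The curve is not required to close up.

The order of $F$ can be arbitrarily close to three. Nevertheless its derivative $DF$ with respect to $\vt$ is skew-adjoint up to a bounded operator. Below $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2(\T)$.

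\begin{prop}\label{prop}
Assume \eqref{G}, let $m\geq3$, and let $(\vt,L)$ be $M$-admissible. For $w\in H^3(\T)$,
\begin{gather}
\|V\|_{H^1}+\|F\|+|\ell|+\|\p_LF\|+|\p_L\ell|\leq C,\label{p1}\\
|\la w,DF\,w\ra|\leq C\|w\|^2,\qquad |D\ell\,w|\leq C\|w\|.\label{p2}
\end{gather}
If $\vt$ is smooth, then also
\begin{equation}\label{p3}
\|\p^mF-DF\,\p^m\vt\|\leq C\|\vt'\|_{H^{m-1}}.
\end{equation}
Here $C=C(M,m)N_{m+2}(G;M)$.
\end{prop}

Our main result follows from these estimates.

\begin{thm}\label{main}
Assume \eqref{G}. Let $k\geq4$ be an integer, and let $D_0$ be the interior of an embedded closed $H^k$ curve. There are $T>0$ and a unique regular patch solution on $[0,T]$ with $D(0)=D_0$. Its constant speed parameterization belongs to $C([0,T];H^k)$ and depends continuously, in that space, on the initial curve in $H^k$.

If the initial pair is $M$-admissible, $T$ depends only on $M$ and on a bound for $N_5(G;2M)$.
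\end{thm}

This covers every $\al<3$ and both versions of Ohkitani's model. The next theorem shows that the range cannot be enlarged. At its endpoint one finds the flow of Goldstein and Petrich \cite{GoP}, under which the curvature solves the modified KdV equation.

\begin{thm}\label{sharp}
(a) Suppose that $G>0$ and $r|G'|\leq CG$ near $0$, and that $\int_0^1r^2G\,dr=\infty$. Let $D$ be the interior of an embedded $H^4$ curve. If the limit \eqref{B} is finite for every test function, then $D$ is a disc.

(b) Let a smooth embedded closed curve move with normal velocity $\p_s\kappa$ for $0\leq t\leq T_1$, and let $(\vt,L)$ be its angle and length. For $G=(3-\al)r^{-\al}$ with $\al<3$ close to $3$, the regular patch solution with the same datum exists on $[0,T_1]$, and $\|\vt_\al-\vt\|+|L_\al-L|\leq C(3-\al)$ there.
\end{thm}

Finally we turn to arbitrary times. When $\al\geq2$ the energy is a nonlocal perimeter, in the sense of \cite{CRS}, and it prevents the two phases from mixing. Assume that
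\begin{equation}\label{K}
G>0,\quad r^j|G^{(j)}|\leq C_jG\ \mbox{ for all } j,\quad \int_{\R^2}\min(1,|x|)\,G\,dx<\infty,\quad\int_{\R^2}G\,dx=\infty,
\end{equation}
and put $P(A)=\int_A\int_{A^c}G(x-y)\,dydx$. These conditions hold for $r^{-\al}$ with $2<\al<3$, and for \eqref{ohk}.

\begin{thm}\label{global}
Assume \eqref{K}, and let $|A_0|+P(A_0)<\infty$.

(a) There are sets $A(t)$ with $\chi_{A(t)}\in C([0,\infty);L^1)$, $A(0)=A_0$, $|A(t)|=|A_0|$ and $P(A(t))\leq P(A_0)$, such that for all test functions
\begin{equation}\label{diss}
|\mathcal{R}(A;\vp,t)|\leq C_G\int_0^t\|\nabla^2\vp\|_{L^\infty}\big(P(A_0)-P(A(t'))\big)dt'.
\end{equation}

(b) If $G\leq Cr^{-2}$, as in \eqref{ohk}, they can be chosen to satisfy \eqref{weak} exactly.

(c) If $A_0$ is the interior of a smooth embedded closed curve, any family with the properties in (a) coincides, up to null sets, with the regular patch solution for as long as the latter exists.
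\end{thm}

For $2<\al<3$ we do not know whether the defect allowed in \eqref{diss} can occur, and we make no claim of uniqueness after a singularity.

Constant speed parameterizations were brought to the patch problem in \cite{G}. Our uniqueness proof follows the scheme of \cite{CCG}: put both solutions in such a parameterization, then estimate the difference of their first derivatives. The new point is \eqref{p2}, which is proved separately for each chord $\e$ with a gain of $\e^2$. Theorem \ref{global}(c) combines the calibrations of nonlocal perimeters due to Cabr\'e \cite{Ca} and Pagliari \cite{Pa} with the relative energy method of Fischer, Hensel, Laux and Simon \cite{FHLS}. The formulation \eqref{diss} is of the energy-variational type of \cite{EL}.

Proposition \ref{prop} is proved in section 2, and the three theorems in sections 3, 4 and 5.

\section{Estimates in the constant speed parameterization}

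Fix $m\geq3$ and an $M$-admissible pair. Since $\vt'$ has mean $2\pi$, both $\vt'$ and $\vt''$ are bounded in terms of $M$. Put $X_m=\|\vt'\|_{H^{m-1}}$, which is comparable to $1+\|\p^m\vt\|$, and
$$
\Gamma=\Gamma(\e)=\sum_{i\leq m+1}\sup\big\{r^i|G^{(i)}(r)|:\ \e/M^2\leq r\leq M\e\big\}.
$$
Bounding each supremum by the integrals of the function and of its derivative, and using Fubini's theorem, we get
\begin{equation}\label{Gamma}
\int_0^{1/2}\e^2\Gamma\,d\e\leq C(M,m)N_{m+2}(G;M).
\end{equation}
So it suffices to prove bounds for fixed $\e$ with the factor $\e^2\Gamma$.

We write
$$
a=\delta_+\vt,\qquad c=|\overline{e^{i\vt}}|^2=\int_0^1\!\!\int_0^1\cos\big(\vt(\g+\sigma\e)-\vt(\g+\tilde\sigma\e)\big)d\sigma d\tilde\sigma ,
$$
so that $|a|+|a'|\leq C\e$ and $|1-c|+|c'|\leq C\e^2$. We split $\Phi=ga+R$, where
$$
g=LG(L\e),\qquad R=\rho(a,c)=L\big(G(L\e\sqrt c)\sin a-G(L\e)a\big).
$$
The coefficient $g$ does not depend on $\g$. At the values of $a$ and $c$ that occur,
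\begin{equation}\label{rho}
|\p_a^i\p_c^j\rho|\leq C\,\Gamma\,\e^{(3-i-2j)_+},\qquad i+j\leq m+1 .
\end{equation}
In particular $|R|+|R'|\leq C\e^3\Gamma$. We shall use Moser's inequality
\begin{equation}\label{moser}
\Big\|\prod_i\p^{k_i}f_i\Big\|\leq C\sum_i\|f_i\|_{H^{n}}\prod_{j\neq i}\|f_j\|_{L^\infty},\qquad \sum_ik_i\leq n .
\end{equation}

\begin{lemma}\label{rem}
We have $\|R\|_{H^{m-2}}+\|\p^mR-DR\,\p^m\vt\|_{H^1}\leq C\e^2\Gamma X_m$.
\end{lemma}

\emph{Proof:} Let $1\leq n\leq m+1$. By the chain rule, $\p^nR$ is a finite sum of averages of products
$$
\beta\prod_{i=1}^j\Delta_i\p^{l_i}\vt,\qquad 1\leq l_1\leq\dots\leq l_j,\qquad \sum_i l_i=n,
$$
where each $\Delta_i$ is a difference of two translations of size at most $\e$. Each derivative of $c$ contributes either at least two factors, or one factor together with a sine of size $O(\e)$. Hence \eqref{rho} gives $|\beta|\leq C\Gamma\e^{(3-j)_+}$.

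The terms with $j=1$ add up to $DR\,\p^n\vt$, and their norms are at most $C\e^2\Gamma\|\p^n\vt\|$. The function $\p^mR-DR\,\p^m\vt$ and its derivative contain only terms with $j\geq2$, so it remains to bound those.

If $j\geq3$, write each of the first two differences as $O(\e)$ times an average of translates of $\p^{l_i-1}\vt''$. The other factors are differences of translates of $\p^{l_i-1}\vt'$. We have gained $\e^2$, and $n-j\leq m-2$ derivatives fall on $\vt'$ and $\vt''$.

If $j=2$, do this for the first difference only, since $\beta$ supplies the other power of $\e$. We are left with translates of $\p^{l_1-1}\vt''$ and $\p^{l_2-2}\vt''$, which carry $n-3\leq m-2$ derivatives. When $l_2=1$ they are simply $\vt''$ and $\vt'$.

In both cases \eqref{moser} and Minkowski's inequality give the bound $C\e^2\Gamma X_m$. \hfill$\square$

\medskip
\emph{Proof of Proposition \ref{prop}:} The function $\delta_-\delta_+\vt$ is $\e^2$ times an average of translates of $\vt''$. By Lemma \ref{rem} and \eqref{Gamma},
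\begin{equation}\label{Vest}
\|V\|_{H^{m-2}}\leq CX_m,\qquad \|V\|_{H^1}+\|V\|_{L^\infty}\leq C.
\end{equation}
The same bounds hold for $W'=\ell-\vt'V$. Differentiating $\Phi$ in $L$ amounts to replacing $G$ by $(G+rG')/L$. This proves \eqref{p1}.

We turn to \eqref{p2}. We have
\begin{equation}\label{DF}
L\,DF\,w=-(DV\,w)'+Ww'-\vt'\,\p^{-1}\big(w'V+\vt'\,DV\,w\big),
\end{equation}
where
$$
DV\,w=\int_0^{1/2}\delta_-(D\Phi\,w)\,d\e,\qquad D\Phi\,w=(g+p)\,\delta_+w+q\,Dc\,w,
$$
with $p=\p_a\rho$ and $q=\p_c\rho$. By \eqref{rho},
$$
|p|+|p'|\leq C\e^2\Gamma,\qquad |q|+|q'|\leq C\e\Gamma .
$$
Moreover
$$
Dc\,w=\int_0^1\mu(\g,\sigma)\,w(\g+\sigma\e)\,d\sigma,\qquad \mu=-2\int_0^1\sin\big(\vt(\g+\sigma\e)-\vt(\g+\tilde\sigma\e)\big)d\tilde\sigma,
$$
and Taylor's formula gives
$$
\mu=-\e\vt'(\g)(2\sigma-1)+O(\e^2),\qquad \p_\sigma\mu=-2\e\vt'(\g)+O(\e^2),\qquad \p_\g\mu=O(\e).
$$
In particular
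\begin{equation}\label{DR}
\|Dc\,w\|\leq C\e\|w\|,\qquad \|DR\,w\|\leq C\e^2\Gamma\|w\|.
\end{equation}
The same holds with $H^1$ norms on both sides, which justifies differentiating under the integral in $\e$. Writing $w'(\g+\sigma\e)=\e^{-1}\p_\sigma[w(\g+\sigma\e)]$ and integrating by parts in $\sigma$, we also find
\begin{equation}\label{Dc}
(Dc\,w)'=-\vt'\big(w(\g+\e)+w(\g)-2\bar w\big)+z,\qquad \|z\|\leq C\e\|w\|.
\end{equation}

Let $f=\p^{-1}(\vt'w)$, so that $\|f\|_{H^1}\leq C\|w\|$. Since $\p^{-1}$ is skew-adjoint, $L\la w,DF\,w\ra=I_1+I_2+I_3+I_4$, where
$$
I_1=-\la w,(DV\,w)'\ra,\quad I_2=\la w,Ww'\ra,\quad I_3=\la fV,w'\ra,\quad I_4=\la\vt'f,DV\,w\ra .
$$
One integration by parts and \eqref{Vest} give $|I_2|+|I_3|\leq C\|w\|^2$.

The adjoint of $\delta_-$ is $-\delta_+$, so $I_1=\int_0^{1/2}(I_{1,1}+I_{1,2})\,d\e$ with
$$
I_{1,1}=\big\la\delta_+w,((g+p)\delta_+w)'\big\ra,\qquad I_{1,2}=\la\delta_+w,(q\,Dc\,w)'\ra .
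$$
As $g$ is constant, $I_{1,1}=\frac12\int p'(\delta_+w)^2d\g=O(\e^2\Gamma\|w\|^2)$. In $I_{1,2}$ the size of the integrand gives only one power of $\e$. The second comes from the identities
\begin{equation}\label{id}
\delta_+w\,\big(w(\g+\e)+w(\g)\big)=\delta_+(w^2),\qquad 2\bar w\,\delta_+w=\e\,(\bar w^2)' .
\end{equation}
Indeed, by \eqref{DR}, \eqref{Dc} and \eqref{id},
\begin{align*}
I_{1,2}&=-\int q\vt'\big(\delta_+(w^2)-\e(\bar w^2)'\big)d\g+O(\e^2\Gamma\|w\|^2)\\
&=\int\big(\delta_-(q\vt')\,w^2-\e(q\vt')'\,\bar w^2\big)d\g+O(\e^2\Gamma\|w\|^2).
\end{align*}
Since $|(q\vt')'|\leq C\e\Gamma$, this is $O(\e^2\Gamma\|w\|^2)$. Thus $|I_1|\leq C\|w\|^2$.

Next, $I_4=-\int_0^{1/2}\la\delta_+(\vt'f),g\,\delta_+w+DR\,w\ra\,d\e$, and the part with $DR\,w$ is controlled by \eqref{DR}. For the other part we note that
$$
(\vt'f)'=(\vt')^2w+h,\qquad h=\vt''f-\vt'\int\vt'w\,d\g,\qquad \|h\|_{H^1}\leq C\|w\| .
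$$
Therefore $\delta_+(\vt'f)=\e\big((\vt')^2\bar w+\bar h\big)$ up to an error of norm $C\e^2\|w\|$. Using \eqref{id} again,
$$
\la\delta_+(\vt'f),\delta_+w\ra=-\e^2\int\vt'\vt''\,\bar w^2d\g-\e\la\delta_-\bar h,w\ra+O(\e^2\|w\|^2)=O(\e^2\|w\|^2).
$$
Hence $|I_4|\leq C\|w\|^2$, and the first inequality in \eqref{p2} follows. The second follows from \eqref{Vest}, \eqref{DR} and
$$
D\ell\,w=-\la V',w\ra+\int_0^{1/2}\big(g\la\delta_-\delta_+\vt',w\ra-\la\delta_+\vt',DR\,w\ra\big)d\e .
$$

It remains to prove \eqref{p3}. Put $E=\p^mV-DV\,\p^m\vt$. Lemma \ref{rem} gives $\|E\|_{H^1}\leq CX_m$. By Leibniz's rule and \eqref{DF},
$$
L(\p^mF-DF\,\p^m\vt)=-E'-\vt'\p^{-1}(\vt'E)+J_1-\vt'\p^{-1}J_2,
$$
where
$$
J_1=\sum_{l=1}^{m-1}\binom ml\p^{l-1}W'\;\p^{m-1-l}\vt'',\qquad J_2=\sum_{l=1}^{m-1}\binom ml\p^l\vt'\;\p^{m-l}V .
$$
By \eqref{moser} and \eqref{Vest}, $\|J_1\|\leq CX_m$. In $J_2$ we rewrite the term $l=1$ by means of
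$$
\vt''\p^{m-1}V=(\vt''\p^{m-2}V)'-\vt'''\p^{m-2}V .
$$
The first summand contributes at most $CX_m$ to $\|\p^{-1}J_2\|$. All that remains of $J_2$ consists of products $\p^i\vt'''\,\p^jV'$ with $i+j=m-3$. Both $\vt'''$ and $V'$ are bounded by $C$ in $L^2$ and by $CX_m$ in $H^{m-3}$. By interpolation, these products are bounded by $CX_m$ in $L^1$. Since $\p^{-1}$ maps $L^1$ to $L^\infty$, the proof is complete. \hfill$\square$

\section{Existence and uniqueness for the patch problem}

This section contains the proof of Theorem \ref{main}. We first check that regular patch solutions are the same as solutions of \eqref{sys}.

Let $D$ be bounded by an $M$-admissible closed curve, and let $G^\delta(r)=G(\max(r,\delta))$. This kernel is locally Lipschitz, and its gradient is $\nabla G$ restricted to $|x|>\delta$. So the expression under the limit in \eqref{B}, with its factor $-\frac12$, equals
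\begin{equation}\label{trunc}
\int_D\nabla^\perp(G^\delta*\chi_D)\cdot\nabla\vp\,dx=\oint V^\delta\vp\,ds,
\end{equation}
where $V^\delta$ is given by \eqref{V} with kernel $G^\delta$. The integrands of $V^\delta$ and $V$ agree for $\e>M^2\delta$. The pointwise bound on $\delta_-\Phi$ uses only one derivative of the kernel, so the remaining part of $V^\delta$ is at most
$$
C\delta^3\sup_{\delta\leq r\leq M^3\delta}(|G|+r|G'|)\leq CN_2(G;M^3\delta)\longrightarrow0 .
$$
Thus $V^\delta\to V$ uniformly and $B(D;\vp)=\oint V\vp\,ds$. For a moving curve with the regularity in our definition, \eqref{weak} is therefore equivalent to $x_t\cdot n=V$ for almost every $t$.

Given a regular solution, take $L^{-1}\int_0^\g|x'|$ as the new parameter. By the chain rule this preserves the class $L^\infty H^4\cap\mathrm{Lip}\,H^1$. A further shift $\g\mapsto\g+\g_0(t)$, with $\g_0(0)=0$ and $L\dot\g_0=-\int x_t\cdot\tau\,d\g$, removes the mean of the tangential velocity. The resulting pair solves \eqref{sys} and is admissible uniformly in time. It determines the curve through $x_t=(W-iV)e^{i\vt}$.

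\medskip
\emph{Uniqueness.} Let $(\vt_1,L_1)$ and $(\vt_2,L_2)$ be $M$-admissible solutions of \eqref{sys}, and put $w=\vt_1-\vt_2$ and $\lambda=L_1-L_2$. While $\|w\|_{L^\infty}\leq1/(2M)$, the segment joining the two pairs is $2M$-admissible. Integrating the derivatives of $F$ and $\ell$ along that segment and using \eqref{p1} and \eqref{p2}, we obtain
\begin{equation}\label{stab}
\frac d{dt}\big(\|w\|^2+\lambda^2\big)\leq C\big(\|w\|^2+\lambda^2\big).
\end{equation}
Since $w'$ is bounded, smallness of $\|w\|$ implies smallness of $\|w\|_{L^\infty}$. So \eqref{stab} holds on the whole time interval if the data are close enough. For two solutions with the same initial domain we choose the same initial base point. Then $w(0)=0$ and $\lambda(0)=0$, and the solutions coincide.

\medskip
\emph{Existence.} Let the initial pair be $M$-admissible. Approximate the curve in $H^k$ by smooth curves whose pairs are $\frac32M$-admissible. Multiply $G$ by a smooth cutoff in $r/\delta$ and by a fixed cutoff at large $r$, to get $G_\delta\in C_c^\infty(0,\infty)$ equal to $G$ on $[\delta,2M]$. Then
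$$
N_j(G_\delta;2M)\leq C_jN_j(G;2M),\qquad N_j(G-G_\delta;2M)\to0 .
$$
For the kernel $G_\delta$, the velocity generated by any set has bounded derivatives of all orders. Picard iteration for the flow map gives a global smooth patch solution, which we parameterize as above.

As long as its pair is $2M$-admissible, Proposition \ref{prop} gives, uniformly in $\delta$,
$$
\|\vt_t\|+|L_t|\leq C,\qquad \frac d{dt}\|\p^m\vt\|^2\leq C_m\big(1+\|\p^m\vt\|^2\big),\quad m\geq3 .
$$
By interpolation, $\|\vt(t)-\vt(0)\|_{L^\infty}\leq Ct^{1/2}$ for $t\le1$, which controls the arc-chord quantity. A continuity argument with $m=3$ shows that the pair stays $2M$-admissible up to a time $T$ with the stated dependence. On that interval
\begin{equation}\label{tame}
\sup_{[0,T]}\|\p^m\vt\|\leq C_m\big(1+\|\p^m\vt(0)\|\big),\qquad m\geq3 .
\end{equation}
The curves are bounded in $L^\infty H^k\cap\mathrm{Lip}\,H^1$, so a subsequence converges in $C([0,T];C^3)$. We pass to the limit in \eqref{V} by dominated convergence, after applying \eqref{p1} to the kernel $G-G_\delta$. The limit is a regular patch solution. It satisfies \eqref{tame} for each $m$ for which the right-hand side is finite.

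\medskip
\emph{Continuity.} We use frequency envelopes, as in \cite{IT}. Let $x_0^j$ be the truncation of the initial curve to frequencies at most $2^j$. Let $(\vt^j,L^j)$ be the corresponding smooth solution, for $j$ large. Set
$$
e_j=2^{-j/2}+\sum_{l\geq0}2^{-|j-l|/2}\,2^{kl}\|x_0^{l+1}-x_0^l\| .
$$
This sequence is square summable, and its tails are uniformly small when $x_0$ ranges over a compact subset of $H^k$.

On bounded subsets of $H^4$ with $|x'|$ bounded below, the map $x\mapsto(\vt,L)$ is locally Lipschitz from $H^1$ to $L^2\times\R$. By the chain rule and \eqref{moser}, it also satisfies $\|\p^k\vt\|\leq C\|x\|_{H^{k+1}}$. Hence \eqref{stab} and \eqref{tame} give, on $[0,T]$,
$$
\|\vt^{j+1}-\vt^j\|\leq C2^{-(k-1)j}e_j,\qquad \|\vt^{j+1}-\vt^j\|_{H^k}\leq C2^je_j .
$$
The part of $\vt^{j+1}-\vt^j$ at frequencies near $2^l$ thus has $H^{k-1}$ norm at most $C2^{-|j-l|}e_j$. Young's inequality yields
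$$
\sup_{[0,T]}\|\vt-\vt^J\|_{H^{k-1}}^2\leq C\sum_{j\geq J}e_j^2 .
$$
For fixed $J$, the solution $\vt^J$ is continuous in time and in the datum with values in $H^{k-1}$, by \eqref{stab}, \eqref{tame} and interpolation. The same is then true of $\vt$. Since $x'=Le^{i\vt}$, and the mean of $x$ is found by integrating $x_t$, the theorem follows. \hfill$\square$

\section{The threshold $\al=3$}

Here we prove Theorem \ref{sharp}. In part (a), the truncated kernels satisfy $r|(G^\delta)'|\leq CG^\delta$ near $0$, uniformly in $\delta$. Their values at comparable small radii are therefore comparable. The splitting $\Phi=ga+R$ gives
$$
\delta_-\Phi=L\e^2G^\delta(L\e)\big(\vt''+o(1)\big)\qquad\mbox{as }\e\to0,
$$
uniformly in $\g$ and $\delta$. Put $m_\delta=\int_0^1r^2G^\delta dr$, which tends to infinity. Any range $\e\geq\e_0$ contributes a bounded amount to $V^\delta$. Hence $V^\delta/m_\delta\to L^{-2}\vt''=\p_s\kappa$ uniformly. If \eqref{trunc} has a finite limit for every $\vp$, then $\p_s\kappa=0$, and $D$ is a disc.

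In part (b), the quantities $N_j(G;M)$ are bounded uniformly for $2\leq\al<3$, while $\int_0^{1/2}\e^3\Gamma\,d\e\leq C(3-\al)$. For the smooth pair $(\vt,L)$ we have $\delta_-\Phi=g\e^2\vt''+O(\e^3\Gamma)$ in $C^1$, and
$$
\int_0^{1/2}g\e^2d\e=L^{-2}(L/2)^{3-\al}.
$$
So \eqref{V} equals $\p_s\kappa+O(3-\al)$ in $C^1$. Normalizing its tangential velocity to have mean zero, we see that $(\vt,L)$ solves \eqref{sys} up to an error $O(3-\al)$ in $L^2\times\R$.

Let $(\vt,L)$ be $M$-admissible on $[0,T_1]$. As long as $(\vt_\al,L_\al)$ is $2M$-admissible, the proof of \eqref{stab} gives the asserted estimate, and the energy inequality with $m=4$ bounds $\|\p^4\vt_\al\|$ uniformly. By interpolation, $\vt_\al-\vt$ is small in $H^3$. For $\al$ close to $3$ the pair is therefore $\frac32M$-admissible, and Theorem \ref{main} continues it up to $T_1$. \hfill$\square$

\section{Global patch solutions and weak-strong uniqueness}

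In this last section we prove Theorem \ref{global}. Note that \eqref{K} implies \eqref{G}, and also $|G_b|\leq C\|\nabla b\|_{L^\infty}G$. If $b$ is divergence free, $G_b(x,\cdot)$ has integral zero on each circle centered at $x$. Hence, whenever $|A|+P(A)<\infty$,
\begin{equation}\label{B2}
B(A;\vp)=\frac12\int_A\int_{A^c}G_b\,dydx,\qquad b=\nabla^\perp\vp .
\end{equation}
We regularize with
$$
K^\delta(r)=G(r)\Big(\frac{r^2}{r^2+\delta^2}\Big)^4 .
$$
These kernels increase to $G$ and satisfy the derivative bounds in \eqref{K} uniformly in $\delta$. As $G\leq Cr^{-3}$ near $0$, each of them is integrable and has two bounded derivatives on $\R^2$. Let $P_\delta$ and $B_\delta$ be the corresponding energy and form.

\medskip
\emph{Proof of (a):} For $K^\delta$ the velocity is bounded and Lipschitz, so there is a global solution $A_\delta(t)$ carried by an area preserving flow. Its energy
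$$
P_\delta(A)=|A|\,\|K^\delta\|_{L^1}-\int_AK^\delta*\chi_A
$$
is conserved, because $u\cdot\nabla(K^\delta*\chi_A)=0$. Thus $P_\delta(A_\delta(t))\leq P(A_0)$. By \eqref{B2}, for $\vp$ independent of time,
\begin{equation}\label{lip}
\Big|\frac d{dt}\int_{A_\delta(t)}\vp\,dx\Big|\leq C\|\nabla^2\vp\|_{L^\infty}P(A_0).
\end{equation}
A subsequence of $\chi_{A_\delta(t)}$ therefore converges weakly for every $t$. Applying \eqref{lip} to dilated cutoffs shows that no mass escapes to infinity.

Let $J_\epsilon$ be $G\chi_{\{|x|>\epsilon\}}$ divided by its integral $n_\epsilon$. By \eqref{K}, $n_\epsilon\to\infty$ as $\epsilon\to0$. For $\delta\leq\epsilon$ we have $K^\delta\geq G/16$ on $|x|>\epsilon$, so
$$
\|\chi_{A_\delta(t)}-J_\epsilon*\chi_{A_\delta(t)}\|_{L^1}\leq 32P(A_0)/n_\epsilon .
$$
By the Kolmogorov--Riesz theorem, the convergence is strong in $L^1$ for every $t$. The limit is then a characteristic function $\chi_{A(t)}$ with $|A(t)|=|A_0|$, and $P(A(t))\leq P(A_0)$ by Fatou's lemma. The same compactness turns its weak continuity in time into continuity in $L^1$.

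Fix $t$. Over the region $\epsilon<|x-y|<1/\epsilon$, the integrals defining $P_\delta(A_\delta)$ and $B_\delta(A_\delta;\vp)$ in the form \eqref{B2} converge to those for $A$. Outside it, the integrand of $B_\delta$ is at most $C\|\nabla^2\vp\|_{L^\infty}$ times that of $P_\delta$. Letting $\epsilon\to0$, we get
$$
\limsup_{\delta\to0}|B_\delta(A_\delta;\vp)-B(A;\vp)|\leq C\|\nabla^2\vp\|_{L^\infty}\big(P(A_0)-P(A)\big).
$$
All these quantities are uniformly bounded, and integration in time gives \eqref{diss}. \hfill$\square$

\medskip
\emph{Proof of (b):} Put $z=x-y$ and $r=|z|$. Since $\operatorname{div}b=0$,
$$
K^\delta_b(x,y)=\sum_{i,j}\p_jb_i(x)\;r(K^\delta)'(r)\Big(\frac{z_iz_j}{r^2}-\frac{\delta_{ij}}2\Big)+O\big(\min(1,r)G(r)\big).
$$
The error is integrable in $z$. The convolution kernels in the sum are $O(r^{-2})$, have gradients $O(r^{-3})$, and have mean zero on circles. By the Calder\'on--Zygmund theorem \cite[Ch.~II, \S3]{St}, they are bounded on $L^2$ uniformly in $\delta$. Hence, by \eqref{B},
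$$
|B_\delta(A_\delta;\vp)-B_\delta(A;\vp)|\leq C\|\chi_{A_\delta}-\chi_A\|_{L^2}\to0 .
$$
Also $B_\delta(A;\vp)\to B(A;\vp)$, by dominated convergence in \eqref{B2}. So \eqref{weak} passes to the limit. \hfill$\square$

\medskip
For (c), let $D(t)$ be the regular solution on a compact time interval. It is smooth in space and time by Theorem \ref{main}. For a small $\epsilon>0$ we choose three smooth functions:
\begin{itemize}
\item $d(x,t)$ is negative in $D(t)$, positive outside its closure, and constant far away. It equals the signed distance within $3\epsilon$ of $\p D(t)$, and $|d|>3\epsilon$ elsewhere.
\item $\omega(x,t)\in[0,1]$ equals $1$ for $|d|\leq\epsilon$ and vanishes for $|d|\geq2\epsilon$.
\item $S:\R\to[-1,1]$ is odd and equals $\sgn$ outside $(-\epsilon,\epsilon)$.
\end{itemize}
Define
$$
\zeta(x,y)=\omega(x)\omega(y)\sgn\big(d(y)-d(x)\big)+\big(1-\omega(x)\omega(y)\big)S\big(d(y)-d(x)\big).
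$$
Then $\zeta$ is antisymmetric, $|\zeta|\leq1$, and $\zeta=1$ on $D\times D^c$. For $x\in\p D$ we have $\zeta(x,y)=\sgn d(y)$.

\begin{lemma}\label{cal}
Let $b(x,t)$ be smooth with bounded derivatives. As $\delta\to0$, the functions
$$
H^\delta(x,t)=\int\zeta(x,y)K^\delta(x-y)\,dy,\qquad H_b^\delta(x,t)=\int\zeta(x,y)K_b^\delta(x,y)\,dy
$$
converge uniformly, with all derivatives, to test functions $H$ and $H_b$.
\end{lemma}

\emph{Proof:} The second summand of $\zeta$ is smooth and vanishes on the diagonal. After the substitution $y=x+z$, its contribution to the integrand and all its $(x,t)$ derivatives are $O(\min(1,|z|)G(|z|))$, which is integrable.

For the first summand we use tubular coordinates $x=\Psi(\xi)$, with $\xi\in\T\times(-3\epsilon,3\epsilon)$ and $\xi_2=d$. Let $\mathcal{K}(\xi,\tilde\xi)$ be $K^\delta$ or $K^\delta_b$ in these coordinates, multiplied by $\omega$ and by the Jacobian at both points, and extended by zero. It is symmetric. By \eqref{K}, all $(\xi,t)$ derivatives of $\mathcal{K}(\xi,\xi+z)$ are $O(G(|z|))$. The contribution of this summand, multiplied by the Jacobian at $\xi$, is
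$$
\int\sgn(z_2)\,\mathcal{K}(\xi,\xi+z)\,dz=\frac12\int\sgn(z_2)\big(\mathcal{K}(\xi,\xi+z)-\mathcal{K}(\xi-z,\xi)\big)dz .
$$
The last integrand and all its derivatives are $O(|z|G(|z|))$, on a bounded set. Dominated convergence finishes the proof. \hfill$\square$

\medskip
\emph{Proof of (c):} By antisymmetry and Lemma \ref{cal}, any set with $|A|+P(A)<\infty$ satisfies
$$
\int_AH\,dx=\int_A\int_{A^c}\zeta\,G,\qquad \int_AH_b\,dx=\int_A\int_{A^c}\zeta\,G_b .
$$
Consequently
\begin{equation}\label{Q}
Q(A):=P(A)-\int_AH=\int_A\int_{A^c}(1-\zeta)G\geq0,\qquad
\Big|B(A;\vp)-\frac12\int_AH_{\nabla^\perp\vp}\Big|\leq C\|\nabla^2\vp\|_{L^\infty}Q(A),
\end{equation}
and $Q(D)=0$. We claim that on $\p D$
\begin{equation}\label{three}
V=\tfrac12\p_sH,\qquad H_t+\tfrac12H_{\nabla^\perp H}=0,\qquad d_t+\tfrac12H_{\nabla^\perp d}=0 .
\end{equation}

On $\p D$ we have $H^\delta=\|K^\delta\|_{L^1}-2K^\delta*\chi_D$, and the normal velocity generated by $K^\delta$ is $-\p_s(K^\delta*\chi_D)$. This velocity tends to $V$, by \eqref{p1} applied to $G-K^\delta$. The first identity follows.

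For the other two, let a divergence free field $v$ move a domain and one of its boundary points $x$. After changing variables by the flow, the derivative of $\int(\chi_{D^c}-\chi_D)(y)K^\delta(x-y)dy$ is seen to be $H_v^\delta(x)$. By the first identity, $v=-\frac12\nabla^\perp H$ has normal component $V$, so it transports $D(t)$. In the limit $\delta\to0$ we get $H_t+v\cdot\nabla H=H_v$. Since $v\cdot\nabla H=0$, this is the second identity. At a frozen time, $v=\nabla^\perp d$ preserves $D$ and equals $\tau$ on $\p D$. So $H_{\nabla^\perp d}=\p_sH=2V=-2d_t$, which is the third.

The energy of $D(t)$ is constant. Indeed, with $v=-\frac12\nabla^\perp H$,
$$
\frac d{dt}P(D)=\int_D\int_{D^c}G_v=-B(D;H)=-\frac12\oint H\,\p_sH\,ds=0 .
$$
Thus $\int_{D(t)}H=P(A_0)$ for all $t$. Now take the test function $\vp=d-H$, and set
$$
Z(t)=\int(\chi_{A(t)}-\chi_{D(t)})\,\vp\,dx=\big(P(A_0)-P(A(t))\big)+Q(A(t))+\int_{A(t)\triangle D(t)}|d|\,dx .
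$$
The three terms on the right are nonnegative, and $Z(0)=0$. We subtract \eqref{weak} for $D$ from \eqref{diss} for $A$ and apply \eqref{Q}, to obtain
$$
Z(t)\leq\int_0^t\!\!\int(\chi_A-\chi_D)\big(\vp_t+\tfrac12H_{\nabla^\perp\vp}\big)dxdt'+C\int_0^tZ\,dt' .
$$
The function $\vp_t+\frac12H_{\nabla^\perp\vp}$ is bounded and Lipschitz, and it vanishes on $\p D$ by \eqref{three}. It is therefore bounded by $C|d|$, and $Z(t)\leq C\int_0^tZ\,dt'$. Gronwall's lemma gives $Z=0$, so $A(t)=D(t)$ up to a null set. \hfill$\square$

\end{document}
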